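\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Iw}{Iw}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
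\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\wu}{\widetilde u}
\newcommand{\wv}{\widetilde v}
\newcommand{\barQl}{\overline{\mathbb Q}_l}
\newcommand{\rhobar}{\overline\rho}

\title[Automorphy of reducible representations]{On the automorphy of reducible $l$-adic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an automorphy lifting theorem for ordinary, essentially conjugate self-dual Galois representations which may be reducible in characteristic zero. If a direct sum of strongly irreducible representations of this kind is congruent to the representation attached to a suitable cusp form, then every summand is automorphic. No summand is assumed to be residually automorphic, and nothing is assumed about the residual image.
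\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An automorphy lifting theorem deduces the automorphy of a Galois representation $\rho$ from that of its reduction $\rhobar$. The purpose of this paper is to show that it can be enough for $\rhobar$ to be a \emph{summand} of an automorphic residual representation of larger dimension. Let $F$ be an imaginary CM field and $l$ an odd prime with $\zeta_l\notin F$, and put $F_\infty=F(\zeta_{l^\infty})$. By `polarized' we mean essentially conjugate self-dual, totally odd and unramified almost everywhere. Our main result (Theorem \ref{main}) is the following.

\begin{maintheorem}
Let $\pi$ be an $\iota$-ordinary RAECSDC automorphic representation of $\GL_N(\mathbb A_F)$ such that $r_{l,\iota}(\pi)|_{G_{F_\infty}}$ is irreducible. Let $\rho_1,\dots,\rho_s$ be ordinary polarized representations of $G_F$, with multipliers congruent to that of $r_{l,\iota}(\pi)$, such that
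\[ (\rhobar_1\oplus\dots\oplus\rhobar_s)^{ss}\cong\overline r_{l,\iota}(\pi)^{ss}. \]
Suppose either that \textup{(a)} $s=1$ and $\rho_1|_{G_{F_\infty}}$ is irreducible, or that \textup{(b)} $F\not\subset F^+(\zeta_l)$ and each $\rho_i$ is strongly irreducible. Then each $\rho_i$ is ordinarily automorphic.
\end{maintheorem}

Thorne's ordinary lifting theorem \cite[Theorem 9.1]{Tho12} is the case in which $s=1$ and $\rhobar_1(G_{F(\zeta_l)})$ is adequate. The notion of adequacy was relaxed in \cite{Tho17}. Reducible residual representations are allowed in \cite{SW99,Pan22,DT26} in dimension two, and in \cite{Tho15,ANT20} in any dimension when there is a Steinberg place. In all of these theorems the $l$-adic representation is irreducible, and the automorphic input has the same dimension as the output. Our main point is therefore case (b); case (a) is a step in its proof. As far as we know, the constituents of $\overline r_{l,\iota}(\pi)$ were not known to be automorphic even when each is conjugate self-dual with large image. Corollary \ref{constituents} treats that situation. We do not treat an arbitrary constituent: the remaining constituents must admit lifts as in the theorem.

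Here is the idea for $s=2$. After twisting $\rho_2$, we find a place $v$ at which $y=\rho_1\oplus\rho_2$ satisfies a level raising condition exactly. The deformations of $y$ which are Steinberg at $v$ are generically irreducible, so by (a) they form Hida families. We want to lower the level at $y$. Conjugation by $\diag(1,-1)$ acts on these deformations, and a suitable inert place $w$ provides a function $f$ which is odd for this action. Galois cohomology shows that the norm of $f$ to weight space vanishes to \emph{odd} order at $y$. On the other hand, this norm is the determinant of the square of an intertwining operator at $w$. If there were no old forms at $y$, the Petersson pairing would force the order to be \emph{even}.

To prove (a), we join $\rho_1$ to $r_{l,\iota}(\pi)$ by a family of representations with large image, ramified at Taylor--Wiles places, and carry automorphy along this family.

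Several ingredients come from earlier work. Patching at a one-dimensional prime is due to Skinner--Wiles \cite{SW99}, and we use ultraproducts in the manner of \cite{Pan22,NT23}. Limits of Galois groups appear in \cite{DT26}. We use Taylor's method \cite{Tay08} for changing the level. The successive approximation in Section \ref{galois} is in the spirit of Elkik's theorem and of the relative deformation theory of \cite{FKP21}. Parity arguments with self-dual lattices were used to raise the level by Bella\"iche and Graftieaux \cite{BG06}. Tensoring with an induced character is Harris's trick, as in \cite{BLGGT}.

In Section \ref{prelim} we recall what we need about automorphic forms. In Section \ref{galois} we construct families of Galois representations, and in Section \ref{patching} we use them to prove (a). Section \ref{finiteness} deduces some properties of ordinary deformation rings. Section \ref{parity} contains the parity argument, and Section \ref{lifting} completes the proof.

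\section*{Notation}

We follow \cite{Tho12} for the group $\cG_n$, its character $\nu$, its representation $\ad$, and the terms RAECSDC, ordinary, $\iota$-ordinary and ordinarily automorphic. We fix $\iota:\barQl\cong\mathbb C$. The coefficient field $K\subset\barQl$ has integers $\cO$, uniformizer $\varpi$ and residue field $k$, and is enlarged when necessary. We write $\mathcal C_\cO$ for the category of complete Noetherian local $\cO$-algebras with residue field $k$, and $\epsilon$ for the cyclotomic character. Frobenius elements are geometric, and $q_v$ is the size of the residue field at $v$.

Throughout, $l$ is odd and $F$ is an imaginary CM field with $\zeta_l\notin F$. We put $d=[F^+:\bbQ]$ and $\delta=\delta_{F/F^+}$. If a place $u$ of $F^+$ splits in $F$, then $\wu$ is a chosen place above it. Irreducible means absolutely irreducible, and \emph{strongly irreducible} means irreducible on every open subgroup. A strongly irreducible representation of $G_F$ is irreducible on $G_{F_\infty}$.

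\section{Automorphic forms and their Galois representations}\label{prelim}

A \emph{polarized representation} is a continuous homomorphism $r:G_{F^+}\to\cG_n(A)$, unramified almost everywhere, with $r^{-1}(\cG_n^0(A))=G_F$, whose multiplier $\mu=\nu\circ r$ comes from a totally odd de Rham character. We write $\rho:G_F\to\GL_n(A)$ for its restriction, and often speak of $\rho$ in place of $r$. By \cite[Lemma 2.1.1]{CHT}, each $\gamma\in G_{F^+}-G_F$ gives a perfect pairing with
\begin{equation}\label{pairing}
\langle\rho(g)a,\rho(\gamma g\gamma^{-1})b\rangle=\mu(g)\langle a,b\rangle,\qquad \langle a,\rho(\gamma^2)b\rangle=-\mu(\gamma)\langle b,a\rangle .
\end{equation}

If $\pi$ is RAECSDC, then $r_{l,\iota}(\pi)$ is polarized \cite{BC11}. At each finite place it is pure and satisfies local-global compatibility \cite{Car12,Car14}. It is ordinary if and only if $\pi$ is $\iota$-ordinary (\cite[\S5]{Ger}, \cite[\S2]{Tho15}). Automorphy is unaffected by algebraic twists, and by soluble CM base change which preserves irreducibility. A representation is automorphic if its induction along a soluble extension of CM or totally real fields is irreducible and automorphic. See \cite[\S2.2]{BLGGT}. Twisting as in the proof of \cite[Theorem 7.1]{Tho12}, we may make congruent multipliers equal, and then give them any convenient value.

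A \emph{good extension} of $F$ is one of the form $FL^+$, where $L^+/F^+$ is a tower of cyclic totally real extensions, linearly disjoint from the field cut out by $\epsilon$ and the representations under discussion. The Galois group of that field has open Frattini subgroup, so at each stage this is a condition of disjointness from a finite extension. Good extensions therefore exist with any prescribed Galois completions at finitely many finite places \cite[Lemma 4.1.2]{CHT}.

\begin{lemma}\label{lattice}
Let $r,r'$ be polarized representations over $K$ with the same multiplier and with $\rhobar^{ss}\cong\rhobar'^{ss}$. After enlarging $K$ and conjugating, they take values in $\cG_n(\cO)$ and have the same reduction $\overline r$, with $\rhobar$ semisimple.
\end{lemma}
\begin{proof}
Integral models exist by \cite[Lemma 2.1.5]{CHT}. Choose a maximal flag of $G_F$-stable isotropic subspaces in the reduction. Conjugation by the value of a corresponding cocharacter at a small fractional power of $\varpi$ replaces the reduction by its associated graded. This is the orthogonal sum of a semisimple hyperbolic part and an anisotropic part. Over $\overline k$ the latter is an orthogonal sum of pairwise non-isomorphic irreducibles, each with a unique pairing up to scalars. Both parts are thus determined by $\rhobar^{ss}$.
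\end{proof}

Suppose that the places $u\mid l$ split in $F$. We call $\rho$ \emph{triangular}, with characters $\chi_{u,1},\dots,\chi_{u,n}$, if for all $u\mid l$ and $g,g_1,\dots,g_n\in G_{F_{\wu}}$ we have
\begin{equation}\label{triangular}
\det(X-\rho(g))=\prod_i(X-\chi_{u,i}(g)),\qquad \prod_{i=1}^n(\rho(g_i)-\chi_{u,i}(g_i))=0.
\end{equation}
Over a field there is then a stable flag with these graded pieces in some order. Over an Artinian ring with residually distinct characters, \eqref{triangular} is equivalent to the existence of such a flag in the given order; cf.\ \cite[\S6.2]{ACC}. The \emph{weight} is the restriction of the characters to inertia. It is a point of $\Lambda^+=\cO[[(\cO_{F^+,l}^\times)^n]]$.

We call the weights of ordinary representations \emph{classical}. A classical weight is \emph{generic} if, for every $u\mid l$, the characters $\chi_{u,1},\dots,\chi_{u,n},\epsilon$ of inertia are multiplicatively independent. Such weights are Zariski dense if each $[F^+_u:\bbQ_l]>n$. If $\rho$ has generic weight, the Zariski closure of $\rho(G_{F_\infty})$ contains a maximal torus of $\GL_n$. Each of its components then contains a coset of this torus in its normalizer, so the regular semisimple elements are dense in $\rho(G_{F_\infty})$.

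Call $F$ \emph{standard} if moreover $F/F^+$ is unramified at all finite places. In this case let $G$ be the unitary group of the form $\sum x_i\overline x_i$ on $F^n$, and take $\mu=\epsilon^{1-n}\delta^n$. For a tame level $U$, let $M(U)$ be the Pontryagin dual of the space of ordinary forms of level $U(\mathfrak l^\infty)$ with coefficients in $K/\cO$, as in \cite[\S8]{Tho12}. It is finite free over $\cO[[T_1]]$ for any torsion-free open subgroup $T_1\subset(\cO_{F^+,l}^\times)^n$. Let $\bbT(U)$ be the algebra generated by the unramified Hecke operators at split places and the diamond and $U$-operators above $l$. It is reduced, and carries a determinant of $G_F$ in the sense of \cite{Che14}, together with characters $\chi_{u,i}$. The semisimple representation at each of its points is triangular. The points of classical weight come from ordinary automorphic representations of $G$. These admit base change to $\GL_n$, and conjugate self-dual $\iota$-ordinary cuspidal representations unramified at the inert places all arise in this way. See \cite{Ger,Lab}. We call $\rho$ \emph{$l$-adically automorphic} if, with its characters in some order, it is a point of some $\bbT(U)$.

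\section{Galois theory}\label{galois}

Let $1\to M\to\cE\to\cE'\to1$ be an extension of profinite groups, with $M$ a finite abelian $l$-group. Suppose given a homomorphism $G_{F^+}\to\cE'$ and local lifts $s_v$ to $\cE$ at all places, almost all unramified. Let $e$ be the obstruction $2$-cocycle, and $b_v$ the local trivializations of $e$ defined by the $s_v$. If $\phi$ is a $1$-cocycle in $M^\vee(1)$, then $e\cup\phi=dh$, because $H^3(F^+,\mathbb G_m)=0$. The formula $o(\phi)=\sum_v\operatorname{inv}_v(b_v\cup\phi-h)$ defines the usual obstruction functional on $H^1(F^+,M^\vee(1))$. It has the following properties.
\begin{itemize}
\item[(O1)] It is functorial in the extension, and $o(\phi|_{G_{L^+}})=[L^+:F^+]\,o(\phi)$.
\item[(O2)] If a global lift exists and differs from $s_v$ by $x_v\in H^1(F_v^+,M)$, then $o=\pm\sum_v\langle x_v,\cdot\rangle$.
\item[(O3)] Given a Selmer structure $\cL$, a global lift with all $x_v\in\cL_v$ exists if and only if $o$ vanishes on the dual Selmer group.
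\end{itemize}
For (O3), note that on everywhere locally trivial classes $o$ is the Poitou--Tate pairing with $e$. Its vanishing there gives a global lift, and one concludes by (O2) and the Poitou--Tate sequence.

Fix $A\in\mathcal C_\cO$ with maximal ideal $\fm$, an ideal $I\subset\fm$, and an integer $c\geq1$. Put $J_a=I\fm^a$. Call a representation over a quotient of $A$ \emph{$c$-large} if the $A$-span of $\rho(G_{F_\infty})$ contains $\fm^cM_n$.

\begin{lemma}\label{trace}
There is an integer $b\geq1$, depending only on $(A,I,c)$, with the following property. Let $r$ be $c$-large over $A/\fm^{b+c}$, let $a\geq0$, and put $D_i=(J_{a+i}/J_{a+b+c})^\vee$. Let $\phi$ be a cocycle of $G_{F^+}$ in $\ad r\otimes D_0(1)$ with $\tr\phi(g)\rho(g)=0$ for all $g\in G_{F_\infty}$. Then $\phi$ becomes a coboundary in $\ad r\otimes D_{b-1}(1)$.
\end{lemma}
\begin{proof}
The module $\bigoplus_a\fm^c\otimes_AJ_a$ is finite over the Rees algebra of $\fm$, and the kernel of its map to $\bigoplus_aJ_a$ is killed by $\fm^c$. By Artin--Rees there is therefore an $e$ such that multiplication identifies $\fm^e(\fm^c\otimes J_a)$ with $J_{a+c+e}$ for every $a$. We take $b=3c+e+1$.

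The map $\partial(g)=\phi(g)\rho(g)$ extends to a derivation of $A[G_{F_\infty}]$ whose values have trace zero. If $\rho(w)=0$, then $\tr\partial(w)\rho(g)=\tr\partial(wg)=0$ for all $g$, so $\fm^c\partial(w)=0$. After passing to $D_c$, the derivation thus factors through the span $W$ of $\rho(G_{F_\infty})$. For $f\in\fm^c$ put $X_f=\sum_i\partial(fe_{i1})e_{1i}$, where the $e_{ij}$ are matrix units. Expanding $\sum_i\partial(wfe_{i1})e_{1i}$ in two ways gives
\[ f\partial(w)=X_fw-wX_f\qquad(w\in W). \]
The map $f\mapsto X_f$ is a matrix of functionals on $\fm^c\otimes J_{a+c}$. By the choice of $e$ it defines a matrix $X$ over $D_{2c+e}$, and $\partial(w)=Xw-wX$ there.

After subtracting a coboundary, $\phi$ is therefore inflated from $\Gal(F_\infty/F^+)$, and its values commute with $W$. They become scalar over $D_{3c+e}$. Finally, the abelian group $\Gal(F_\infty/F^+)$ acts on the scalars through $\epsilon\delta$. This is non-trivial modulo $l$, since $\zeta_l\notin F$, so the cohomology vanishes.
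\end{proof}

Over a field the same calculation is simpler. It shows that if $\rho|_{G_{F_\infty}}$ is irreducible, then every non-zero class $\phi$ has $\tr\phi(g)\rho(g)\neq0$ for some $g\in G_{F_\infty}$.

\begin{proposition}\label{interpolation}
Let $S$ be a finite set of split places containing those above $l$. Let $r_0$ be a $c$-large polarized representation over $A/I$, unramified outside $S$, and for $u\in S$ let $\rho_u$ be a lift of $\rho_0|_{G_{F_{\wu}}}$ to $A$. Let $\xi':A/I\to\cO$ be a point such that regular semisimple elements are dense in $\xi'\rho_0(G_{F_\infty})$, and let $x:A\to k[[t]]$ be a surjection with $x(I)\neq0$.

After a good extension in which $S$ splits completely, there are for all large $m$ a set $Q_m$ of split places, of size independent of $m$, and a lift $r_m$ of $r_0$ to $A/J_m$, unramified outside $S\cup Q_m$, such that:
\begin{enumerate}
\item At the places above $u\in S$, $\rho_m$ is conjugate to $\rho_u$ under $1+M_n(I)$.
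\item If $v\in Q_m$, then $q_v\equiv1\bmod l^{2m}$ and $\rho_m(\tau_v)=1+a_v\rho_m(\varphi_v)$ with $a_v\in I$. Here $\varphi_v$ is a Frobenius lift and $\tau_v$ a generator of tame inertia.
\item The images under $\xi'$ and $x$ of the discriminant of $\rho_m(\varphi_v)$ have valuation bounded independently of $m$.
\item Modulo $J_2$, the group $\rho_m(G_{F_\infty})$ contains $1+M_n(I)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1.} We show that for any $N$, after a good extension, $r_0$ lifts to $A/J_N$ so that the lift is unramified outside $S$, satisfies (1), and has $\rho(G_{F_\infty})\supset1+M_n(I/J_N)$.

It suffices to pass from $A/J$ to $A/J'$, where $\fm J\subset J'\subset J\subset I$. Put $M=\ad\overline r\otimes J/J'$. At $S$ take the local lifts given by the $\rho_u$. For each element of $M$ choose a new split place with $q_v\equiv1\bmod l$ at which $\rhobar$ is trivial, and take a local lift sending $\tau_v$ to that element. At the other finite places take unramified lifts.

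Let $X\subset H^1(F^+,M^\vee(1))$ be the group of classes inflated from the splitting field of $M^\vee(1)$. A good extension of degree $l$, split at the chosen places, leaves $X$ unchanged, and makes $o|_X$ zero by (O1). A class which is locally trivial almost everywhere lies in $X$. So if we allow arbitrary lifts at a large enough finite set of further places, the dual Selmer group lies in $X$, and (O3) gives a global lift. The inertia groups at the new places show that $\rho(G_{F_\infty})\supset1+M$. One more good extension kills the ramification outside $S$.

\emph{Step 2.} Let $b$ be as in Lemma \ref{trace}, and let $\Gamma$ be the commutator subgroup of $1+M_n(J_b)$. The group $x(\Gamma)$ is Zariski dense in $\SL_n$. By compactness there is an $N_1$ such that each of its cosets in $\GL_n(k[[t]])$ contains an element whose discriminant has valuation less than $N_1$. Apply Step 1 with $N=N_1+2b+c+2$. The resulting representation $r$ is $c$-large. The field $F$ is now fixed.

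Let $L$ be the field cut out by $r\bmod\fm^b$ and $\zeta_{l^b}$. Let $L'$ be its maximal abelian extension of exponent $l^b$ unramified outside $S$. Choose finitely many $\sigma_i\in G_{F_\infty}$ representing the image of this group in $\Gal(L'/F^+)$. Multiplying them by commutators from $G_{LF_\infty}$, we may assume that the discriminant of $x\rho(\sigma_i)$ has valuation less than $N_1$. After a small perturbation, $\xi'\rho_0(\sigma_i)$ is also regular semisimple. Given $m$, let $Q_m$ consist of one place for each $i$, with Frobenius sufficiently close to $\sigma_i$. In particular $q_v$ is as close to $1$ as we wish.

\emph{Step 3.} Let $a\geq N-b+1$. Suppose that we have a lift over $A/J_{a+b-1}$ satisfying (1) and (2), which agrees with $r$ modulo $J_{N-b+1}$. We find one over $A/J_{a+b}$ which agrees with it modulo $J_a$. This will prove the proposition, since (3) and (4) depend only on the reduction modulo $J_{N-b+1}$.

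Choose local lifts of the given representation to $A/J_{a+b+c}$, of the required form. At $Q_m$ we simply lift $\rho(\varphi_v)$ and $a_v$. Consider the lifting problem for $A/J_{a+b}\to A/J_a$, with kernel $M=\ad r\otimes J_a/J_{a+b}$. Take $\cL_u=0$ for $u\in S$, and the unramified classes outside $S\cup Q_m$. For $v\in Q_m$ take the classes of cocycles sending $\tau_v$ into $(J_a/J_{a+b})\rho(\varphi_v)$. As $a_v\in\fm^b$, these preserve the form (2).

A dual Selmer class $\phi$ is unramified at each $v\in Q_m$, and satisfies $\tr\phi(\varphi_v)\rho(\varphi_v)=0$. It factors through $\Gal(L'/F^+)$, so $\tr\phi(g)\rho(g)=0$ for all $g\in G_{F_\infty}$. By (O1), $o(\phi)$ is the value of the functional for $A/J_{a+b+c}\to A/J_{a+b-1}$ on the image of $\phi$ in $H^1(F^+,\ad r\otimes D_{b-1}(1))$. That image is zero by Lemma \ref{trace}. We conclude by (O3).
\end{proof}

We shall pass to the limit in $m$ along a fixed non-principal ultrafilter. Let $Q_m$ be any sets of split places of the same size. Let $\Pi_m$ be the Galois group over $F^+$ of the maximal pro-$l$ extension, unramified outside $S\cup Q_m$, of the field cut out by $\overline r$ and $\zeta_l$. These groups have a bounded number of generators. We write them as quotients of one finitely generated virtually pro-$l$ group $\widetilde\Pi$, compatibly with their common quotient unramified outside $S$. Let $\Pi$ be the quotient of $\widetilde\Pi$ by the set of limits of elements of the kernels. A homomorphism or cocycle with finite target factors through $\Pi$ if and only if it factors through almost all $\Pi_m$. The decomposition groups at $S$ and the elements $\varphi_v,\tau_v$ have limits in $\Pi$. We index the latter by a set $Q$. The $r_m$ of Proposition \ref{interpolation} converge to a representation $r_\infty:\Pi\to\cG_n(A)$.

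\section{A patching argument}\label{patching}

Our patched modules need not be finitely generated. For a module $H$ over a Noetherian ring $P$, let $Z(H)$ be the union of the supports of its finitely generated quotients. Equivalently, $\fp\in Z(H)$ if and only if $\Hom_P(H,P/\fp)\neq0$.

\begin{lemma}\label{support}
Let $P$ be a power series ring over $\cO$ of dimension $e+g$, with $g\geq1$. Let $C$ be a complex of flat $P$-modules in homological degrees $[0,g]$, and put $H=H_0(C)$. Let $\fa$ be an ideal whose elements act null-homotopically on $C$. Suppose that $\fp\in Z(H)$, and that each component of $V(\fa)$ through $\fp$ has special fibre of dimension less than $e$. Then $\fp$ lies in an irreducible closed subset of dimension $e$ contained in $Z(H)$.
\end{lemma}
\begin{proof}
Put $\fb=P\cap\fa P_\fp$, and choose $h\notin\fp$ with $h\fb\subset\fa$. There is a system of parameters $f_1,\dots,f_g,z_1=\varpi,z_2,\dots,z_e$ with $f_i\in\fb$. Put $B=\cO[[z_2,\dots,z_e]]$, so that $P$ is finite free over $B[[f]]$.

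Let $L$ be a $B$-module of finite length. The terms of $C\otimes_BL$ have local cohomology along $(f)$ only in degree $g$. The spectral sequence with terms $H^i_{(f)}(H_j(C\otimes L))$ therefore abuts to zero in negative degrees. Since $hf$ kills the homology, $h$ kills the terms with $i>0$, and $hH_1\subset H^0_{(f)}(H_1)$. It follows that $h^g$ kills $H_1(C\otimes L)$. Hence $h^g$ kills the kernel of $H\otimes L'\to H\otimes L''$ for any inclusion $L'\subset L''$ of finite length modules.

Let $E$ be the injective hull of the residue field of $B$. It is the union of the modules $B/(z_1^a,\dots,z_e^a)$, and $\End E=B$. Suppose that $m\in H$ is killed by every element of $\Hom_B(H,B)=\Hom_B(H\otimes E,E)$. Then $m\otimes E=0$, so $h^gm\in(z_1^a,\dots,z_e^a)H$ for all $a$. Thus every $P$-linear map $H\to P/\fp$ kills $m$.

Each $\lambda\in\Hom_B(H,B)$ defines a $P$-linear map $H\to\omega=\Hom_B(P/(f),B)$, sending $m$ to $p\mapsto\lambda(hpm)$. Suppose that $\fp$ is in the support of none of the images. As $\omega$ is Noetherian, some $h'\notin\fp$ kills all of them. Every $\lambda$ then kills $hh'H$, which contradicts $\fp\in Z(H)$. So $\fp$ lies in the support of some image. This image is finite and torsion-free over $B$, so its support has pure dimension $e$.
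\end{proof}

\begin{theorem}\label{irreducible}
Let $\pi$ be an $\iota$-ordinary RAECSDC representation of $\GL_n(\mathbb A_F)$, and put $\rho'=r_{l,\iota}(\pi)$. Let $\rho$ be polarized with the same multiplier, and suppose that it stabilizes a full flag at each place above $l$. Suppose that $\rho$ and $\rho'$ are irreducible on $G_{F_\infty}$, and that $\rhobar^{ss}\cong\rhobar'^{ss}$. Then, up to twist, $\rho$ is $l$-adically automorphic over a good extension. If $\rho$ is ordinary, it is ordinarily automorphic over $F$.
\end{theorem}
\begin{proof}
The last sentence follows from the one before by classicality and soluble descent.

\emph{Step 1: reductions.} Twist so that $\mu=\epsilon^{1-n}\delta^n$. After a good extension, $F$ is standard and $\rho,\rho'$ are unramified outside a set $S=S_l\sqcup\Sigma$ of split places, at which $\rhobar^{ss}$ is trivial. We may also assume the following. At $u\in\Sigma$, inertia acts unipotently and $q_u$ is very close to $1$. At $u\in S_l$, we have $[F_u^+:\bbQ_l]>n^2+1$, and $\epsilon$ and the diagonal characters of $\rho,\rho'$ are trivial on the torsion of $F_{\wu}^\times$. Let $\Lambda$ be the corresponding component of $\Lambda^+$, a power series ring over $\cO$ in $nd$ variables. We move $\pi$ in its Hida family so that $\rho'$ has generic weight and is still irreducible on $G_{F_\infty}$. Then we apply Lemma \ref{lattice}.

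For $u\in S_l$, the scheme of lifts with a stable flag and weight in $\Lambda$ is geometrically irreducible \cite[\S3.3]{Tho15}. Let $R_u$ be its reduced image in the space of lifts together with characters. For $u\in\Sigma$ we use the rings $R_u^1$ and $R_u^\eta$ of \cite[Proposition 3.16]{Tho12}, where $\eta$ is a tuple of distinct characters of $l$-power order. They agree modulo $\varpi$, and their components have dimension $1+n^2$ and characteristic zero. The second is irreducible. In the first, each prime minimal over $\varpi$ contains a unique minimal prime.

\emph{Step 2: joining $\rho$ to $\rho'$.} Put
\[ A=\Big(\widehat\bigotimes_{u\in S_l}R_u\ \widehat\otimes\ \widehat\bigotimes_{u\in\Sigma}R_u^1\Big)[[t]]. \]
The representations $\rho,\rho'$ give points $\xi,\xi':A\to\cO$, where we send $t$ to $0$ and $\varpi$ respectively. Let $I=\ker\xi\cap\ker\xi'$. Then $A/I=\cO\times_k\cO$, and $r_0=(r,r')$ is $c$-large for some $c$. Define $x:A\to k[[t]]$ by $t\mapsto t$, by the trivial lifts at $\Sigma$, and by sums of distinct characters at $S_l$. If $\cO$ is large enough, every irreducible component of $\Spec A$ contains $x$.

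Proposition \ref{interpolation} now gives a new field $F$, places $Q$, and $r_\infty:\Pi\to\cG_n(A)$. Let $y\in\{\xi',x\}$, and write $r_y$ for the specialization of $r_\infty$, over the field $E_y=K$ or $k((t))$. Each $\rho_y(\varphi_v)$ is regular semisimple.

Let $\Pi^0$ be the kernel of $\Pi\to\Gal(F_\infty/F^+)$. The group $\rho_y(\Pi^0)$ is irreducible, and its regular semisimple elements are dense. For $y=x$ this holds because, by (4) of the proposition, iterated commutators generate an open subgroup of $\SL_n(k[[t]])$. By the remark after Lemma \ref{trace}, each non-zero class in the finite-dimensional space $H^1(\Pi,\ad r_y(1))$ has non-zero restriction to the subgroup generated by some $\sigma\in\Pi^0$. We may take $\sigma$ regular semisimple at both points $y$. We add to $Q$ finitely many sequences of places whose Frobenius elements tend to such $\sigma$, with $a_v=0$. Then no non-zero class of $H^1(\Pi,\ad r_y(1))$ is trivial at all $v\in Q$.

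\emph{Step 3: deformation rings.} For $*\in\{1,\eta\}$, let $R^*$ classify lifts of $\overline r$ to $\Pi$, together with frames at $S$ and characters at $S_l$, which satisfy \eqref{triangular} with weight in $\Lambda$ and are of type $R_u^*$ at $\Sigma$. We have a map $R^1\to A$, and $R^1/\varpi=R^\eta/\varpi$.

Let $R^1_{\xi'}$ be the completed local ring at $\xi'$. Let $R^*_x$ be that of $R^*\widehat\otimes\cO[[t]]$ at the kernel of its map to $k[[t]]$. Their tangent spaces are computed by continuous lifts of $r_y$. Consider the Selmer structure on $\ad r_y$ which is zero at $S$ and unrestricted at $Q$. Its dual Selmer group vanishes by Step 2, as do $H^0(\ad r_y)$ and $H^0(\ad r_y(1))$. In the Greenberg--Wiles formula each $v\in Q$ contributes $n$, and each real place contributes $-n(n-1)/2$. (To justify the formula for $\Pi$, apply it to $\Pi_m$ with coefficients modulo the $j$th power of a uniformizer of $E_y$, for $m\gg j$. Each length which occurs is $j$ times the corresponding dimension, plus a bounded error.) The tangent space of $R_y^*$ relative to the local rings at $S$ thus has dimension
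\[ n^2+n|Q|-dn(n-1)/2. \]

At $u\in S_l$ no ratio of two of the characters of $r_y$ is $1$ or $\epsilon$. So \eqref{triangular} is formally smooth at $y$, of relative dimension $n^2+[F_u^+:\bbQ_l]n(n+1)/2$. Put
\[ e=1+nd+n|Q|,\qquad e'=n^2(|S|+1). \]
We conclude that $R_y^*$ is a quotient of a power series ring $\cR_y^*$ over the completed tensor product of the local rings. The dimension of $\cR_y^*$ is that of the pullback to $R_y^*$ of an irreducible subset of $\Spec R^*$ of dimension $e+e'$ through $y$.

The ring $\cR^1_{\xi'}$ is regular, by the purity of $\rho'$. The rings $\cR_x^1$ and $\cR_x^\eta$ inherit the properties of $R_u^1$ and $R_u^\eta$ listed in Step 1. Indeed, $r_x$ is trivial at $\Sigma$, and these properties are preserved by completed tensor products and extension of the residue field; see \cite[Lemma 3.3]{BLGHT} and \cite[\S1]{Tho15}.

\emph{Step 4: automorphic forms.} Take Iwahori level at $\Sigma$, with character $*$. At $v\in Q_m$ take the kernel of $\Iw(\wv)\to(\bbZ/l^m)^n$. Let $M_m^*$ be the resulting Hida module, tensored with $\Lambda$ and localized at $\rhobar$.

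The stabilizers of the double cosets are finite subgroups of $\GL_n(F)$. The $l$-parts of their exponents have a bound which is unchanged by good extensions. They therefore have trivial image in $(\bbZ/l^m)^n$ for large $m$, and in the torsion-free quotient of the torus at $l$ in the limit over the level. They are killed by $\eta$ if we choose it to be a high $l$-power, as we may. The arguments of \cite[Lemma 6.4 and Proposition 8.2]{Tho12} then show that $M_m^*$ is finite free over $\Lambda[(\bbZ/l^m)^{n|Q|}]$, and that $M_m^1/\varpi=M_m^\eta/\varpi$.

Choose a surjection from $P^0=\cO[[x_1,\dots,x_g]]$ onto the Noetherian ring which classifies lifts of the residual determinant to the index two subgroup of $\widetilde\Pi$, together with characters $\chi_{u,i}$. Put $S_\infty=\Lambda[[\bbZ_l^{n|Q|}]]$, of dimension $e$, and $P=S_\infty\widehat\otimes P^0$. The Koszul complex on the elements $x_i\otimes1-1\otimes x_i$ is a resolution $C_m$ of $M_m^*$, of length $g$, by free modules over $\Lambda[(\bbZ/l^m)^{n|Q|}]\widehat\otimes P^0$. Let $C$ be the inverse limit over $j$ of the ultraproducts of the $C_m/\fm_P^j$. It is a complex of flat $P$-modules. Put $H^*=H_0(C)$. Then $H^*/\fm_P^j$ is the ultraproduct of the $M_m^*/\fm_P^j$.

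Let $\fa$ be the ideal of limits of elements of the annihilators of the $M^*_m$. It acts null-homotopically on $C$. Identities in the Hecke algebras pass to $P/\fa$. Thus the determinant over $P/\fa$ factors through $\Pi$, is conjugate self-dual, and satisfies the trace identities expressing the local conditions. The diamond operators at $v\in Q$ are roots of the characteristic polynomial of $\tau_v$, so $P/\fa$ is finite over the image $\bbT$ of $P^0$. Let $Z^*\subset\Spec\bbT$ be the set $Z(H^*)$, formed over $P^0$. It is the image of the same set formed over $P$. The sets $Z^1$ and $Z^\eta$ agree in characteristic $l$.

Let $V\subset\Spec\bbT$ be an irreducible closed set containing the image of $y$. We claim that its preimage in $\Spec R^*$ has pure dimension $\dim V+e'$ at $y$. The polarized representations with the given determinant form a $V$-scheme of finite type; cf.\ \cite[\S3]{WE}. Near $y$ the determinant is that of an Azumaya algebra \cite[Theorem 2.22]{Che14}. The sign of its involution is constant, as $l$ is odd. So this scheme is smooth of relative dimension $n^2$ near $y$, and the trace identities imply the local conditions there. Completing at $\overline r$ and adding frames proves the claim.

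By the claim and Step 3, Lemma \ref{support} applies at every generization of $y$. We obtain:
\begin{itemize}
\item[($\dagger$)] \emph{The preimage of $Z^*$ in $\Spec R_y^*$ is a union of irreducible components of $\Spec\cR_y^*$.}
\end{itemize}

\emph{Step 5: propagation.} The old forms attached to $\pi$ show that $\xi'\in Z^1$. By ($\dagger$), all of $\Spec R^1_{\xi'}$ maps to $Z^1$. Hence so does a component of $\Spec A$ through $\xi'$, and $x\in Z^1$. Then $x\in Z^\eta$. As $\Spec\cR_x^\eta$ is irreducible, ($\dagger$) shows that it equals $\Spec R_x^\eta$ and maps to $Z^\eta$. So the whole special fibre of $\Spec\cR_x^1$ maps to $Z^1$. Each generic point of that fibre lies on a unique component, so ($\dagger$) shows that $\Spec R_x^1$ maps to $Z^1$.

Let $B$ be the quotient of $A$ by a minimal prime contained in $\ker\xi$. We have shown that there is a non-zero $P^0$-linear map $\lambda:H^1\to B$.

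\emph{Step 6: removing $Q$.} Since $q_v\equiv1\bmod l^{2m}$, the Hecke algebra at $v\in Q_m$ reduces modulo $l^m$ to the group algebra of $(\bbZ\times\bbZ/l^m)^n\rtimes S_n$. Indeed, the quadratic relation $T_s^2=q_v+T_s\sum_{a\in k(v)^\times}\alpha^\vee(a)$ becomes $T_s^2=1$. The completion $\widehat H$ of $H^1$ therefore has an action of $W=S_n^Q$ and of operators $t_{v,i},s_{v,i}$ permuted by $W$, all commuting with $P^0$. By local-global compatibility, $\prod_i(X-t_{v,i}^as_{v,i}^b)$ is the characteristic polynomial of $\varphi_v^a\tau_v^b$. In particular these operators generate a finite $P^0$-algebra.

Let $\cN$ be the quotient of $\widehat H\otimes_{P^0}B$ by the common kernel of the translates of $\lambda$ under this algebra. It is a non-zero finite torsion-free $B$-module. The discriminant of $\rho_\infty(\varphi_v)$ is non-zero in $B$, being non-zero at $x$. So on the geometric generic fibre of $\cN$, the $t_{v,i}$ are diagonalizable and $W$ permutes their joint eigenspaces freely. Hence $e_W=\sum_{w\in W}w$ is non-zero on $\cN$. Moreover $\sum_it_{v,i}^js_{v,i}=\sum_it_{v,i}^j(1+a_vt_{v,i})$ for all $j$, so $s_{v,i}=1+a_vt_{v,i}$ on $\cN$.

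The module $e_W\cN[1/l]$ is a direct summand of $\cN[1/l]$, so $e_W$ is non-zero on $\cN\otimes_{B,\xi}K$. There $s_{v,i}=1$, because $\xi(a_v)=0$. We obtain a map $\lambda':\widehat H\to\cO$, equivariant for $\xi$, which factors through Iwahori level and has $\lambda'e_W\neq0$. At Iwahori level, $e_W$ factors through the Hida module with hyperspecial level at $Q_m$. That module does not depend on $m$, and $\rho$ lies in its support.
\end{proof}

\section{Finiteness theorems}\label{finiteness}

In this section and the next, $F$ is standard, $F\not\subset F^+(\zeta_l)$, and $[F_u^+:\bbQ_l]>n$ for each $u\mid l$. We fix a multiplier and a finite set $S$ of places containing those above $l$. It may contain inert places.

Consider the generic fibre of the space of lifts of a residual determinant of $G_{F,S}$, together with characters $\chi_{u,i}$. A \emph{family} is an irreducible closed subset $C$ of this space, with a dense open subset whose points are triangular, polarized and irreducible on $G_{F_\infty}$.

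Let $y$ be a polarized representation over $K$, with stable flags above $l$. Suppose that it is an orthogonal sum of representations which are irreducible and pairwise non-isomorphic on $G_{F_\infty}$. Let $R_y$ be the complete local $K$-algebra classifying its deformations with flags, unramified outside $S$. It is an algebra over $\Lambda_y$, the completed local ring of $\Lambda^+[1/l]$, which is regular of dimension $nd$. We have $H^0(\ad y)=H^0(\ad y(1))=0$. The usual presentation over the local lifting rings \cite[\S2.2]{CHT} shows that each component of $R_y$ has dimension at least $nd$. This remains true if at some $u\nmid l$ we restrict to a component of the local lifting ring, of dimension $n^2$. The ring $R_y$ is finite over the subring generated by traces and characters; cf.\ \cite[Proposition 3.2]{ANT20}. So a component which is generically irreducible on $G_{F_\infty}$ has as its closure a family of at least the same dimension.

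\begin{proposition}\label{families}\leavevmode
\begin{enumerate}
\item Every family $C$ is finite over $\Lambda^+[1/l]$. If $\dim C\geq nd$, then equality holds, and the ordinary points of generic weight are Zariski dense in $C$.
\item If the generic point of $C$ is strongly irreducible, then so are the points of generic weight in a dense open subset.
\item Finitely many ordinary polarized representations $y$, irreducible on $G_{F_\infty}$, become automorphic over a common Galois CM extension which preserves their images. In particular they are pure at every finite place. For each of them $R_y=\Lambda_y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\rho$ be triangular, polarized and irreducible on $G_{F_\infty}$. As in the proof of \cite[Proposition 3.3.1]{BLGGT}, choose an algebraic character $\psi$ such that $\widetilde\rho=\Ind_{G_F}^{G_{F^+}}(\rho\otimes\psi)$ is symplectic with multiplier $\epsilon^{1-2n}$. Since $F\not\subset F^+(\zeta_l)$, we can make $\widetilde\rho$ irreducible over $F^+(\zeta_{l^\infty})$ by letting $\psi$ ramify at an auxiliary place. If $\rho$ is ordinary, we can make $\widetilde\rho$ ordinary.

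By \cite[Theorem 3.1.2]{BLGGT}, any finite set of symplectic residual representations with such multipliers arises from $\iota$-ordinary cuspidal representations over a totally real Galois extension, disjoint from any given finite extension. There is no hypothesis on the image. The cuspidal representations constructed in its proof are Steinberg above $l$, so their Galois representations are strongly irreducible. We apply Theorem \ref{irreducible} over a suitably disjoint CM quadratic extension. It shows that $\widetilde\rho$ is $l$-adically automorphic over some CM field. If $\rho$ is ordinary, we obtain the potential automorphy in (3).

In (1), a single $\psi$ serves for all points of a dense open subset of $C$. There are countably many fields, levels and orderings of the characters, and each defines a closed subset of $C$. By Baire's theorem one of these is all of $C$. Hida's Hecke algebra is finite over weight space. So the eigenvalues of an open subgroup of $G_F$, and hence of all of $G_F$, are integral over $\Lambda^+$ on $C$. This proves (1).

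An irreducible representation of generic weight which is not strongly irreducible is induced, because its monodromy group contains a maximal torus. It is therefore reducible over one of the finitely many extensions of degree at most $n$ unramified outside $S$. This proves (2).

Finally, a first order deformation of an ordinary $y$ with constant weight is de Rham. By purity its class lies in $H^1_f(F^+,\ad y)$. By the main theorem of \cite{Tho22}, this group vanishes for an automorphic representation which is irreducible on $G_{F_\infty}$, and hence also for $y$. So $\Lambda_y\to R_y$ is surjective, and it is an isomorphism because $\dim R_y\geq nd$.
\end{proof}

\section{Deformations of a direct sum}\label{parity}

Let $y_1,y_2$ be strongly irreducible ordinary polarized representations, unramified outside $S$, of dimensions $n_1,n_2$ with $n=n_1+n_2$. Suppose that $y_1\oplus y_2$ is ordinary of generic weight. Fix a surjection $\kappa:G_F\to\bbZ_l$ with $\kappa^c=-\kappa$, and put
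\[ y(T)=y_1\oplus\big(y_2\otimes(1+T)^\kappa\big)\qquad(|T|<1). \]
We call this curve, and its image in weight space, the \emph{twist line}. Call $T$ \emph{good} if $H^2(F_u^+,\ad y(T))=0$ for all $u\in S$ prime to $l$, and no ratio of two of the characters of $y(T)$ at a place above $l$ is $1$ or $\epsilon$. By purity $0$ is good. So all but finitely many $T$ are good.

\subsection*{Raising the level}
A \emph{link} is a pair $(T,\sigma)$, with $T$ good and $\sigma\in G_F$, such that:
\begin{itemize}
\item $\kappa(\sigma)\neq0$, and $\epsilon(\sigma)$ has infinite order;
\item $y(T)(\sigma)$ has distinct eigenvalues, and exactly one ordered pair $(\alpha,\beta)$ of them satisfies $\beta=\epsilon(\sigma)\alpha$;
\item $\alpha$ belongs to the first summand and $\beta$ to the second.
\end{itemize}
Links exist with $T$ outside any finite set. Indeed, take $\sigma$ close to $1$ in an inertia group at which $\kappa$ ramifies, such that the values of the $n$ characters and $\epsilon$ on $\sigma$ are multiplicatively independent. The equation $\beta=\epsilon(\sigma)\alpha$ has $|\kappa(\sigma)|_l^{-1}$ solutions $T$, and the independence excludes other coincidences.

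If $(T,\sigma)$ is a link and $v\notin S$ is a split place with $\Frob_{\wv}$ close to $\sigma$, then Hensel's lemma gives a link $(T_v,\Frob_{\wv})$ with $T_v$ close to $T$. Put $y=y(T_v)$. Its lifting ring at $v$ is a power series ring over $K[[a,b]]/(ab)$. Here $a=\beta-\epsilon(\Frob_{\wv})\alpha$ is formed with the deformed eigenvalues, and $b$ is the monodromy. Let $R^v$ be defined like $R_y$, but with the Steinberg condition $a=0$ at $v$.

Conjugation by $\diag(1_{n_1},-1_{n_2})$ defines an involution $\theta$ of $R_y$ and of $R^v$, so we can speak of even and odd elements. The even elements form the subring generated by traces and characters. The fixed locus of $\theta$ is the locus of reducible deformations, all of which are direct sums. See \cite[\S3]{ANT20}, whose arguments apply with residue field $K$. Any other component is generically strongly irreducible, since the two summands of $y$ are irreducible and non-isomorphic on every open subgroup.

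\begin{lemma}\label{steinberg}
The ring $R^v$ is reduced, and finite flat over $\Lambda_y$. Each component is a branch of a family of dimension $nd$ with strongly irreducible generic point. Let $\overline R{}^v$ be the restriction of $R^v$ to the twist line in weight space. If $f\in R^v$ is odd and $\overline R{}^v/(f)$ has finite length, then this length is odd.
\end{lemma}
\begin{proof}
The local conditions are formally smooth and stable under $\theta$. The even part of $\ad y$ is $\ad y_1\oplus\ad y_2$. The odd part is induced from $G_F$ and has dimension $2n_1n_2$. We apply the Greenberg--Wiles formula to each. The places above $l$ and $\infty$ together contribute $nd$ to the even part and $0$ to the odd part. The place $v$ contributes $-1$ to the even part and $+1$ to the odd part. So
\[ R^v=K[[X_1,\dots,X_i,Y_1,\dots,Y_j]]/(F_1,\dots,F_{i-nd+1},G_1,\dots,G_{j-1}), \]
with the $X$ and $F$ even, and the $Y$ and $G$ odd. Thus each component has dimension at least $nd$.

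Deformations of the two summands are unramified at $v$. By Proposition \ref{families}(3), the fixed locus $Y=0$ is therefore $\Spec\Lambda_y/(a)$. Since $\kappa(\Frob_{\wv})\neq0$, the element $a$ is a uniformizer on the twist line. The fixed locus thus has dimension $nd-1$, and contains no component. Proposition \ref{families}(1) now shows that $R^v$ is finite over $\Lambda_y$, hence a flat complete intersection. Part (3), applied at the ordinary points of each family, shows that it is generically reduced, hence reduced.

The ring $\overline R{}^v/(f)$ is defined by $i$ even and $j$ odd equations. The even equations cut out a reduced point on $Y=0$, so we can solve them for $X$. This leaves $K[[Y]]/(G'_1,\dots,G'_j)$, with each $G'_p$ odd. Consider the flat deformation with equations $G'_p+zY_p$ over $K[[z]]$. In its generic fibre the origin is a reduced point, and $Y\mapsto-Y$ permutes the other geometric points freely. The length is therefore odd.
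\end{proof}

\subsection*{An inert place}
For the rest of this section, $n_1$ and $n_2$ are even, $\mu=\epsilon^{1-n}$, and $S$ contains exactly one inert place $w$. Let $\varphi\in G_{F_w^+}$ be a Frobenius lift. Put $q=q_w$ and $\Phi=\mu(\varphi)^{-1}\rho(\varphi^2)$. We assume:
\begin{itemize}
\item[(W)] On each $y_i$, inertia at $w$ is unipotent with monodromy operator $N$ of rank one, which maps a $q$-eigenvector of $\Phi$ to a $q^{-1}$-eigenvector. The other $n-4$ eigenvalues of $\Phi$ on $y_1\oplus y_2$ are distinct from each other and from $q^{\pm1}$.
\end{itemize}
The character $\kappa$ is trivial at $w$, so (W) holds for each $y(T)$.

For a deformation of $y(T)$, put $B(a,b)=\langle a,Nb\rangle$, using the pairing \eqref{pairing} for $\varphi$. We have $\langle Na,b\rangle=-q^{-1}\langle a,Nb\rangle$, and hence $B(b,a)=B(a,q^{-1}\Phi b)$. Restrict $B$ to the rank two summand on which $\Phi$ is residually $q$. It is perfect there, being residually diagonal and non-degenerate. In a basis adapted to $\theta$, put $f=B_{12}-B_{21}$. This is an odd element. The eigenvalues of $\Phi$ on the summand have the form $q\gamma^{\pm1}$, and
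\begin{equation}\label{pfaffian}
(1-\gamma)(1-\gamma^{-1})=\det(B-{}^tB)/\det B=f^2/\det B .
\end{equation}
The four-dimensional block with monodromy is the tensor product of a two-dimensional Steinberg representation with the unramified representation defined by $B$. We can deform $B$ freely, so $f=0$ is a smooth divisor in the local lifting space.

\begin{lemma}\label{nonvanishing}
Let $(T,\sigma)$ be a link such that all points of $\Spec R_{y(T)}$ are reducible. Then there are places $v$ as above, with $T_v$ arbitrarily close to $T$, such that $\overline R{}^v/(f)$ has finite length.
\end{lemma}
\begin{proof}
Let $R^0$ be the quotient of $R_{y(T)}$ on which $f=0$ and the weight lies on the twist line. These are smooth conditions on the local lifts. The even part of the Selmer group has dimension $1$, and the even part of the dual Selmer group vanishes. If the odd part of the Selmer group has dimension $h$, then the dual Selmer group has a basis $\phi_0,\dots,\phi_h$. There is a corresponding presentation $R^0=K[[X,Y_1,\dots,Y_h]]/(g_0,\dots,g_h)$, in which $g_p$ computes the value on $\phi_p$ of the obstruction for any small extension.

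The element $a_\sigma=\beta-\epsilon(\sigma)\alpha$ of $R^0$ is a uniformizer on the twist line. By hypothesis
\[ R^0/(a_\sigma)=K[[Y_1,\dots,Y_h]]/(\overline g_0,\dots,\overline g_h) \]
is therefore Artinian. In a local ring of dimension $h$, no $h+1$ elements are analytically independent. So there is a non-zero homogeneous polynomial $\mathcal P$ over $K$, some homogeneous lift of which to $K[[Y]]$ vanishes at $(\overline g_0,\dots,\overline g_h)$.

Let $E$ span the $\epsilon(\sigma)$-eigenspace of $\sigma$ in $\ad y(T)$, and put $c_\sigma=(\tr\phi_p(\sigma)E)_p\in K^{h+1}$. We claim that we can arrange $\mathcal P(c_\sigma)\neq0$. Let $\Gamma$ and $\Gamma'$ be the image and kernel of the action of $G_F$ through $\epsilon$ and the deformation over $R^0/\fm a_\sigma$. We may replace $\sigma$ by $\tau\sigma$, with $\tau\in\Gamma'$, without changing the link conditions, $E$, or the ideal $(a_\sigma)$.

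Let $W$ be either off-diagonal block of $\ad y(T)$. It is irreducible, because the monodromy group contains $\SL_{n_1}\times\SL_{n_2}$. The group $\Gamma$ is an extension of a reductive $l$-adic Lie group by a group with graded pieces in copies of $\ad y(T)$. Every constituent of $\ad y(T)$ has a determinant $\psi$ with $\psi\psi^c=1$, and $W(1)$ does not. So $W(1)$ is non-trivial, and is not a Galois conjugate of such a constituent. Hence $H^1(\Gamma,W(1))=0$. By Shapiro's lemma, the values on $\Gamma'$ of any non-zero combination of the $\phi_p$ have projections which span $W(1)$. The vectors $c_{\tau\sigma}-c_\sigma$ thus form a $\bbZ_l$-module spanning $K^{h+1}$. It is Zariski dense, which proves the claim.

Choose places $v_m$ with Frobenius tending to $\sigma$, and form the group $\Pi$ of Section \ref{galois}. Let $R^\infty$ be the analogue of $\overline R{}^v/(f)$ for $\Pi$ and $y(T)$. We show that it is Artinian. Otherwise it has a non-constant point over $K'[[z]]$, for some finite extension $K'/K$. This point is ramified at $v$, since $R^0/(a_\sigma)$ is Artinian. Let $j$ be the order of vanishing of $\rho(\tau_v)-1$. The leading coefficient is a multiple of $E$.

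Modulo $z^j$ we have a point $Y(z)$ of $R^0/(a_\sigma)$. Its obstruction to lifting modulo $z^{j+1}$, as a point of $R^0$, is the coefficient of $z^j$ in $(\overline g_p(Y(z)))_p$. But a lift ramified at $v$ exists, so by (O2) this obstruction is a non-zero multiple of $c_\sigma$. (Rescale $z$ to make the lift integral, and apply (O2) to $\Pi_m$ modulo increasing powers of $\varpi$.) Taking leading terms gives $\mathcal P(c_\sigma)=0$, a contradiction.

It remains to pass from $\Pi$ to $\Pi_m$. Up to nilpotents, our conditions are defined in the lifting rings over $\cO$ by \eqref{triangular}, the equations of the twist line, the equation $\det(\Phi-q)=0$, and the vanishing of a resultant at $v$. These rings are quotients of one power series ring. The ideal for $\Pi$ consists of limits of elements of the ideals for $\Pi_m$, and $y(T_{v_m})$ tends to $y(T)$. After removing the framing variables, the length of each infinitesimal neighbourhood is the corank of a matrix, and so is upper semicontinuous. If the limit ring has length $j$, then the $j$th neighbourhood has length at most $j$ for almost all $m$. By Nakayama's lemma the ring for such an $m$ is Artinian.
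\end{proof}

\subsection*{Lowering the level}
We need two facts about the automorphic side. Write $n=2p$, and let $U$ be a tame level which is Iwahori at $w$, hyperspecial at the other inert places, and of newform type $K_1(\mathfrak n)$ at the split places.

The Iwahori--Hecke algebra at $w$ has type $\widetilde C_p$. It is generated by the finite Hecke algebra and the Bernstein elements $X_1^{\pm1},\dots,X_p^{\pm1}$; see \cite{Lus}. Let $s$ be the simple reflection which inverts $X_p$, and put $\tau=T_s-(q-1)/(1-X_p^{-1})$. The Bernstein relation shows that $\tau$ commutes with $X_i$ for $i<p$, and that
\begin{equation}\label{intertwiner}
\tau X_p=X_p^{-1}\tau,\qquad \tau^2=\frac{(q-X_p)(q-X_p^{-1})}{(1-X_p)(1-X_p^{-1})}.
\end{equation}

\begin{lemma}\label{duality}
There is a perfect $\cO[[T_1]]$-bilinear pairing on $M(U)$ for which $\bbT(U)$, $T_s$ and the $X_i$ are self-adjoint.
\end{lemma}
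\begin{proof}
Complex conjugation $g\mapsto\overline g={}^tg^{-1}$ is an automorphism of $G$. At finite level, consider the pairing $\sum_xh(x)h'(\overline x\omega)$ on forms, for a finite adelic element $\omega$. The adjoint of translation by $g$ is translation by $\omega^{-1}\overline g^{-1}\omega$.

At split places this is a transposition, and we choose $\omega$ diagonal so that it preserves the level. Above $l$ we use the level whose $(i,j)$ entry, for $i>j$, is divisible by $l^{c(i-j)}$, and whose diagonal is $1$ modulo $l^c$. This has the same ordinary forms as the usual level. The operators in $\bbT(U)$ are then self-adjoint. At inert places, any two antilinear isometries differ by an element of $G$. So we can choose $\omega$ to make $g\mapsto\omega^{-1}\overline g\omega$ the conjugation of entries in a hyperbolic basis adapted to the level. At $w$ the adjoint of $T_x$ is then $T_{x^{-1}}$. The longest element $w_0$ of the finite Weyl group is $-1$, so composing with $T_{w_0}^{\pm1}$ makes $T_s$ and the $X_i$ self-adjoint.

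For large $c$ the stabilizers are trivial, and these pairings are perfect. They give perfect pairings over the group rings of the finite quotients of $T_1$. We pass to the limit by compactness.
\end{proof}

The second fact concerns multiplicities. For unramified characters $z_1,\dots,z_{p-2},\gamma$, let
\[ I(z,\gamma)=z_1\times\dots\times z_{p-2}\times\St_2(\gamma)\rtimes1 \]
be the induced representation of $G(F_w^+)$. Let $\pi'$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\mathbb A_F)$, unramified at the other inert places. Suppose that $\pi'_w$ is the base change of an irreducible tempered $I(z,\gamma)$. Then $\pi'$ descends to exactly one automorphic representation of $G$ which is spherical at the other inert places. It has multiplicity one, and its component at $w$ is $I(z,\gamma)$. This follows from Labesse's trace identity \cite[Th\'eor\`eme 5.1]{Lab}, as in the proofs of Th\'eor\`emes 5.4 and 5.9 there: only the principal endoscopic group contributes, and by parabolic descent the twisted character of $\pi'_w$ transfers to the character of $I(z,\gamma)$. It is also a special case of \cite[Theorem 1.7.1]{KMSW}.

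\begin{proposition}\label{descent}
Suppose in addition that $(\overline y_1\oplus\overline y_2)^{ss}\cong\overline r_{l,\iota}(\pi)^{ss}$, where $\pi$ is as in Theorem \ref{irreducible} and has multiplier $\mu$. Then $y_1$ and $y_2$ are ordinarily automorphic.
\end{proposition}
\begin{proof}
It suffices to show that $y(0)$ is a point of some Hecke algebra $\bbT(U)$. It then comes from an automorphic representation of $G$. The base change of this is not cuspidal. Indeed, by Proposition \ref{families}(3) and Brauer induction, the partial $L$-function of $y(0)\otimes y(0)^\vee$ has a double pole at $1$; see the proof of \cite[Theorem 5.5.2]{BLGGT}. So the irreducible representations $y_1$ and $y_2$ are attached to its cuspidal constituents.

Suppose then that $y(0)$ is not such a point. Let $U$ be as above, with $\mathfrak n$ the conductor of $y(0)$ at the split places prime to $l$. The twist line meets $\Spec\bbT(U)$ in a finite set. Choose a link $(T,\sigma)$ with $T$ outside that set.

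Suppose that $R_{y(T)}$ had a generically irreducible component. It would give a family of dimension $nd$ through $y(T)$. A Zariski dense set of its ordinary points would be automorphic, by Theorem \ref{irreducible}. As $T$ is good, these points have the same restrictions to inertia away from $l$ as $y(T)$, by \cite[Lemma 1.3.4]{BLGGT}. They would descend to $G$ with level $U$, so the family would lie in $\Spec\bbT(U)$. This contradicts the choice of $T$.

We can therefore choose $v$ as in Lemma \ref{nonvanishing}, with $T_v$ also outside the finite set. Put $y=y(T_v)$. The argument just given shows that all points of $R_y$ are reducible. Let $U^v$ be obtained from $U$ by multiplying $\mathfrak n$ by $\wv$. Let $\bbT$ and $M$ be the completed localizations of $\bbT(U^v)$ and $M(U^v)$ at $y$. Then $M$ is finite free over $\Lambda_y$. By Lemma \ref{steinberg} and Theorem \ref{irreducible}, each component of $R^v$ maps onto a component of $\bbT$.

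These are all the components of $\bbT$. A generically reducible component would be the whole space of direct sums of deformations of the two summands, for reasons of dimension. Then $\Spec\bbT(U^v)$ would contain the twist line, and hence $y(0)$. A generically irreducible component lifts to a component of the deformation space of $y$ with no condition at $v$, as one sees by applying the proof of Lemma \ref{lattice} along curves through $y$. It is not unramified at $v$, so it is Steinberg.

Fix a geometric generic point of $\Lambda_y$. The points of $\bbT$ above it now correspond to the $\theta$-orbits of points of $R^v$, and each orbit has two elements. At each of them $f\neq0$, so $\gamma\neq1$. Consider a general ordinary point of the corresponding family. There the new vectors at split places and the ordinary vectors above $l$ are unique up to scalars, and the automorphic multiplicity is one. The fibre of the Hida module is therefore the space of Iwahori invariants of $I(z,\gamma)$. It follows that, at each geometric generic point of $\bbT$, the joint generalized eigenvalues of the $X_i$ on $M$ are the exponents of the Jacquet module of $I(z,\gamma)$.

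Let $z_i^0$ be the value of $z_i$ at $y$. Let $V$ and $V'$ be the direct summands of $M$ on which $(X_1,\dots,X_p)$ has residual eigenvalues
\[ (z_1^0,\dots,z_{p-2}^0,q^{-1},q)\qquad\text{and}\qquad(z_1^0,\dots,z_{p-2}^0,q^{-1},q^{-1}) \]
respectively. By (W) and the geometric lemma, exactly two exponents of $I(z,\gamma)$ belong to $V$, namely $(z,\gamma q^{-1},\gamma q)$ and $(z,\gamma^{-1}q^{-1},\gamma^{-1}q)$. By \eqref{pfaffian} and \eqref{intertwiner}, up to units of $\Lambda_y$ we have
\[ \det(\tau^2\mid V)=\det(q-X_p\mid V)=\prod_{\theta\text{-orbits}}f^2=\operatorname{Norm}_{R^v/\Lambda_y}(f). \]
On the twist line, the right side vanishes to order equal to the length of $\overline R{}^v/(f)$. This is odd, by Lemmas \ref{steinberg} and \ref{nonvanishing}.

On the other hand, the pairing of Lemma \ref{duality} is perfect on each of $V$ and $V'$. These modules have the same rank, and the maps $\tau:V\to V'$ and $\tau:V'\to V$ are adjoint. So $\det(\tau^2\mid V)$ is a unit times a square, and vanishes to even order. This contradiction completes the proof.
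\end{proof}

\section{Ordinary automorphy lifting}\label{lifting}

\begin{theorem}\label{main}
Let $F$ be an imaginary CM field, and let $l$ be an odd prime with $\zeta_l\notin F$. For $i=1,\dots,s$, let $\rho_i:G_F\to\GL_{n_i}(\barQl)$ be a continuous representation, and put $N=\sum n_i$. Suppose that:
\begin{enumerate}
\item Each $\rho_i$ is polarized, with multiplier $\mu_i$, and is ordinary at every place above $l$.
\item There is an $\iota$-ordinary RAECSDC representation $\pi$ of $\GL_N(\mathbb A_F)$ such that $r_{l,\iota}(\pi)|_{G_{F(\zeta_{l^\infty})}}$ is irreducible, each $\mu_i$ is congruent to the multiplier of $r_{l,\iota}(\pi)$, and $\overline r_{l,\iota}(\pi)^{ss}\cong\bigoplus_i\rhobar_i^{ss}$.
\item Either
\begin{enumerate}
\item $s=1$ and $\rho_1|_{G_{F(\zeta_{l^\infty})}}$ is irreducible, or
\item $F\not\subset F^+(\zeta_l)$ and each $\rho_i$ is strongly irreducible.
\end{enumerate}
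\end{enumerate}
Then each $\rho_i$ is ordinarily automorphic.
\end{theorem}

An adequate group has no quotient of order $l$. So under the hypotheses of \cite[Theorem 9.1]{Tho12} the residual representation is irreducible on $G_{F_\infty}$, and we are in case (a).

\begin{proof}
Case (a) is Theorem \ref{irreducible}. We assume (b), with $s\geq2$, and prove that $\rho_1$ is automorphic. Twist so that all multipliers are $\mu=\epsilon^{1-2N}$. After a good extension, $F$ is standard, everything is unramified outside a set $S$ of split places, and $[F_u^+:\bbQ_l]>2N$ for $u\mid l$.

By case (a), we may replace each $\rho_i$ by any other strongly irreducible ordinary polarized lift of $\rhobar_i^{ss}$. By Proposition \ref{families}, $\rho_i$ lies on a family of dimension $n_id$. Moving in these families, we can make the sum of any two given $\rho_i$ ordinary of generic weight. Lemma \ref{steinberg} and Proposition \ref{families} then give a strongly irreducible ordinary lift of the sum of their reductions, ramified only at split places. By induction we may assume that $s=2$, and that $\rho_1\oplus\rho_2$ has generic weight. Its image is then Zariski dense in $\GL_{n_1}\times\GL_{n_2}$.

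We now construct representations which satisfy (W). Choose an inert place $w$ whose Frobenius $\varphi$ is close to a complex conjugation. Let $\lambda_{i,1},\dots,\lambda_{i,n_i}$ be the eigenvalues of $\mu(\varphi)^{-1}\rho_i(\varphi^2)$. They are stable under inversion, and they and $q=q_w$ are all residually $-1$. By purity they have complex absolute value $1$. By Zariski density we may assume that the ratios $\lambda_{i,j}/\lambda_{i,1}$, for $i=1,2$ and $j>1$, are distinct from each other and from $1$.

Choose a totally real quadratic extension $L^+/F^+$ which is split at $S$, inert at $w$, and ramified at a non-empty set of places, all split in $F$. It exists by Poitou--Tate duality: the only possible obstruction is the pairing with $\delta$, which vanishes because $\delta$ is unramified. Put $L=FL^+$. The place of $F$ above $w$ splits in $L$ as $w_1w_1^c$. Let $\Gamma$ be the Galois group of the anticyclotomic $\bbZ_l^{2d}$-extension of $L$. Since $w_1\neq w_1^c$, the element $\Frob_{w_1}$ has infinite order in $\Gamma$. So there are characters $\psi_i$ of $\Gamma$ with $\psi_i(\Frob_{w_1})=q/\lambda_{i,1}$. Put
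\[ \sigma_i=\Ind_{G_L}^{G_F}(\rho_i\otimes\psi_i). \]
This is polarized, and has stable flags above $l$. Its two blocks over $L$ differ by an anticyclotomic character of infinite order, so it is irreducible on $G_{F_\infty}$. The eigenvalues of $\Phi$ on it are the $(q\lambda_{i,j}/\lambda_{i,1})^{\pm1}$. They satisfy the distinctness conditions of (W), but $\sigma_i$ is unramified at $w$.

Impose the following condition at $w$ on deformations of $\sigma_i$. The eigenvalues $q^{\pm1}$ stay constant, monodromy between them is allowed, and the orthogonal complement of their eigenspaces is unramified. Such monodromy occurs, for instance in a Tate twist of the cohomology of a Tate curve. So this is a smooth component of the local lifting ring, of dimension $(2n_i)^2$. By Section \ref{finiteness} we obtain a family $C_i$ of dimension $2n_id$ through $\sigma_i$. At its general ordinary points, purity forces the monodromy at $w$ to be non-zero.

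The generic point of $C_i$ is strongly irreducible. Otherwise its restriction to $G_L$ would be a sum of deformations of the two blocks of $\sigma_i$. The eigenvalues $q$ and $q^{-1}$ lie in different blocks, so the monodromy would vanish. By Proposition \ref{families} we can choose strongly irreducible ordinary points $y_i\in C_i$ which satisfy (W), and whose sum is ordinary of generic weight.

Choose an algebraic character $\psi$ of $\Gamma$ with widely spaced Hodge--Tate weights. Then $\Ind_{G_L}^{G_F}(r_{l,\iota}(\pi)\otimes\psi)$ and $\Ind_{G_L}^{G_F}(\rho_1\otimes\psi)$ are ordinary, and irreducible on $G_{F_\infty}$. The first is automorphic, by base change and automorphic induction. Characters of $\Gamma$ are residually trivial, so it has the same semisimplified reduction as $y_1\oplus y_2$. By Proposition \ref{descent}, $y_1$ is ordinarily automorphic. By case (a), so is $\Ind_{G_L}^{G_F}(\rho_1\otimes\psi)$. Hence $\rho_1|_{G_L}$ is automorphic, and so is $\rho_1$.
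\end{proof}

When the constituents have large image, only one of them needs to be given a lift.

\begin{corollary}\label{constituents}
Suppose that $F\not\subset F^+(\zeta_l)$. Let $\pi$ be an $\iota$-ordinary RAECSDC representation such that $r_{l,\iota}(\pi)|_{G_{F_\infty}}$ is irreducible, and let $\mu$ be the multiplier of $r_{l,\iota}(\pi)$. Suppose that $\overline r_{l,\iota}(\pi)^{ss}=\bigoplus_i\rhobar_i$, where the $\rhobar_i$ are pairwise non-isomorphic and irreducible on $G_{F(\zeta_l)}$, with $\rhobar_i^c\cong\rhobar_i^\vee\overline\mu$ and $l\geq2(\dim\rhobar_i+1)$.

Then each $\rhobar_i$ is ordinarily automorphic over a soluble CM extension. Every ordinary polarized lift of any one $\rhobar_i$, with multiplier congruent to $\mu$, is automorphic over $F$.
\end{corollary}
\begin{proof}
By the proof of Lemma \ref{lattice}, each $\rhobar_i$ is polarized. After a good extension, the $\rhobar_i$ and $\overline\epsilon$ are trivial above $l$ and at an auxiliary split place. By \cite[Theorem 4.3.1]{BLGGT}, which gives lifts on prescribed potentially diagonalizable components, each $\rhobar_i$ has an ordinary polarized lift on the Steinberg component at that place. These lifts are potentially automorphic, hence pure, so their monodromy is maximal and they are strongly irreducible. By case (b) of Theorem \ref{main} they are automorphic. The last assertion follows from case (a) and soluble descent.
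\end{proof}

\end{document}
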